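\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\title{On the slope of robust complexity growth\\ in random quantum circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We prove that allowing a small constant error saves only a small fraction of the gates of a random quantum circuit.
Let $U$ be a brickwork circuit of $m$ Haar random two-qubit gates on $n$ qubits, where $n^{\omega(1)}\le m\le 2^{cn}$ for an absolute constant $c>0$.
With probability $1-o(1)$, every circuit of $R$ gates on arbitrary pairs of qubits has process fidelity at most $R/m+o(1)$ with $U$.
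Hence the number of gates needed to approximate $U$ to error $\delta$ in operator norm lies between $(1-\delta^2-o(1))m$ and $m$.
The best earlier constant-error bound for independent Haar random gates was $\Omega(m/\log m)$.
The proof locates the signal-to-noise ratio, $(9+o(1))m\log m$, below which no estimator correlates with $U$ when $U$ is observed in Gaussian noise.
\end{abstract}

Brown and Susskind conjectured that the circuit complexity of a generic quantum evolution increases linearly over an exponentially long time~\cite{BS18}.
A random circuit with $m$ gates has complexity at most $m$.
The strongest form of the conjecture says that this trivial bound is essentially attained, even if the circuit only has to be approximated.

Linear growth of exact complexity was proven in Refs.~\cite{HFK22,Li22}, whereas unitary designs at first gave only sublinear bounds at constant error~\cite{BHH16,BCH21,Haf22}.
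For random circuits of CNOTs and phase rotations, Haferkamp~\cite{Haf23} obtained $m/\mathrm{poly}(n)$ at exponentially small error and $\sqrt m/\mathrm{poly}(n)$ at constant error.
For Haar random gates on random pairs, Ref.~\cite{CHH24} then proved $\Omega(m/n^4)$ at constant error.
Baer and Haah improved this to $\Omega(m/(n\log(nm)))$~\cite{BH26}, and Li reached $\Omega(m/\log m)$~\cite{Li26}.
At exponential times the last bound still misses a factor of order $n$.
Ref.~\cite{LHL26} achieves $\Omega(m)$ at exponential sizes, with an unspecified constant, for a specially constructed ensemble with correlated gates.

In this work we address the leading constant for ordinary brickwork circuits.
We show that the complexity at error $\delta$ is at least $(1-\delta^2-o(1))m$.
For example, an approximation to error $0.1$ asymptotically needs $99\%$ of the original gate count, even with arbitrary long-range gates.
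Our bound concerns unitaries rather than states, and its exponential time window is shorter than those of the works above.

The closest earlier argument is Li's~\cite{Li26}.
From it we take the idea of differentiating with respect to single gates, integrating by parts, and using that the tangent vectors are nearly orthogonal.
That argument shows that $e^{\Omega(m)}$ balls of constant radius are needed to cover a typical set of outputs.
We need the sharp exponent $\frac92m\log m$.
To reach it, we show that any successful estimator of $U$ lets us follow the circuit through time and list decode almost all of its gates to precision $m^{-1/2+o(1)}$.
The resulting threshold is of the kind studied for all-or-nothing transitions in statistics~\cite{RXZ19,NZ20}.

\section{Preliminaries}
Let $D=2^n$ and let $\tau$ be the normalized trace.
On $D\times D$ matrices we use $\langle X,Y\rangle=\tau(X^\dagger Y)$, its norm $\|X\|_2$, and the real inner product $(X,Y)=\mathrm{Re}\langle X,Y\rangle$.
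A \emph{contraction} is a matrix with operator norm $\|X\|_\infty\le1$.
A \emph{standard Gaussian} matrix has independent $N(0,1)$ coordinates in an orthonormal basis for $(\cdot,\cdot)$.
For unitaries, $|\langle V,V'\rangle|^2$ is the process fidelity, and
\begin{equation}\label{eq:dist}
\dist(V,V'):=\sqrt{1-|\langle V,V'\rangle|^2}=2^{-1/2}\|V\otimes\overline V-V'\otimes\overline{V'}\|_2\le\|V-V'\|_\infty
\end{equation}
is a pseudometric. Logarithms without a subscript are natural.

\begin{definition}[Brickwork random circuits]
One \emph{step} applies a layer of gates to the pairs $(1,2),(3,4),\dots$ and then a layer to $(2,3),(4,5),\dots$, with open boundaries.
All gates are independent and Haar distributed on $SU(4)$.
A brickwork random circuit with $m$ gates consists of $m/(n-1)$ steps.
\end{definition}

Throughout, $U$ is such a circuit, $n\to\infty$, and
\begin{equation}\label{eq:range}
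\frac{\log m}{\log n}\to\infty,\qquad m\le2^{cn},\qquad c=10^{-4}.
\end{equation}
Inequalities are asserted for sufficiently large $n$.

We use two results from the literature.
The first is the constant spectral gap of Baer and Haah~\cite{BH26}.
Write $W^{\otimes q,q}=W^{\otimes q}\otimes\overline W^{\otimes q}$.
If $W$ consists of $w$ steps, then for every $q$,
\begin{equation}\label{eq:gap}
\big\|\E\,W^{\otimes q,q}-\E_{V\sim\mathrm{Haar}}V^{\otimes q,q}\big\|_\infty\le e^{-\gamma w},\qquad\gamma=2^{-53}.
\end{equation}
In particular, fixed traceless $X,Y$ with $\|X\|_2=\|Y\|_2=1$ satisfy
\begin{equation}\label{eq:second}
\E|\langle X,W^\dagger YW\rangle|^2\le(D^2-1)^{-1}+e^{-\gamma w}.
\end{equation}
The second is concentration of the Haar measure~\cite[Theorem 5.17]{Mec19}.
If $f:U(D)\to\mathbb R$ is $L$-Lipschitz for the unnormalized Hilbert--Schmidt norm, then
\begin{equation}\label{eq:conc}
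\Pr[|f-\E f|\ge x]\le2\exp\big(-(D-2)x^2/(24L^2)\big).
\end{equation}

\section{Results}
\begin{definition}[Quantum circuit complexity]
An $R$-gate circuit is a product of $R$ gates from $U(4)$, each acting on an arbitrary pair of qubits.
$C_\delta(U)$ is the least $R$ for which some $R$-gate circuit $V$ satisfies $\|U-V\|_\infty\le\delta$.
\end{definition}

\begin{theorem}[Slope of complexity growth]\label{thm:main}
Assume \eqref{eq:range} and fix $\varepsilon>0$.
With probability $1-o(1)$ over $U$, every $R$ and every $R$-gate circuit $V$ satisfy
\begin{equation}\label{eq:fidelity}
|\langle V,U\rangle|^2\le\frac Rm+\varepsilon.
\end{equation}
On this event, for all $0\le\delta\le\sqrt2$,
\begin{equation}\label{eq:complexity}
\big((1-\delta^2/2)^2-\varepsilon\big)\,m\le C_\delta(U)\le m.
\end{equation}
\end{theorem}

Thus $C_\delta(U)/m\to1$ in probability whenever $\delta\to0$, however slowly.
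A layer holds at most $n/2$ gates, so the same fraction of the original depth is necessary too.
The theorem also holds with $m^{o(1)}$ ancillas (Remark~\ref{rem:ancilla}).

Two counts meet in the proof.
Each gate contributes nine parameters, and rounding errors can be made to add in quadrature.
An $R$-gate circuit is therefore described well enough by $\frac92R\log m$ nats.
The harder statement is that $U$ retains all $\frac92m\log m$ nats of its gates at constant resolution.
We prove this next and deduce Theorem~\ref{thm:main} in Section~\ref{sec:growth}.

\section{Estimation bounds}
\begin{theorem}\label{thm:est}
Assume \eqref{eq:range}. Fix $\kappa\in(0,9)$ and $\alpha>0$, and put $t_0=\kappa m\log m$.
Let $\Gamma$ be a standard Gaussian matrix independent of $U$.
For every sequence of measurable maps $F$ from matrices to contractions,
\[
\Pr_U\Big[\E_\Gamma\big(F(\sqrt{t_0}\,U+\Gamma),U\big)\ge\alpha\Big]=o(1).
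\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:est}]
Fix $\kappa'\in(\kappa,9)$ and $\varepsilon>0$ with $\kappa'<9-100\varepsilon$, and put $t=\kappa'm\log m$.

\medskip\noindent\textbf{Blocks and scramblers.}
Write
\[
U=W_NB_NW_{N-1}\cdots W_1B_1.
\]
Each \emph{block} $B_b$ has $n^5$ steps, hence $K=(n-1)n^5$ gates.
For $b<N$, the \emph{scrambler} $W_b$ has $2^{\nu(b)}n^3$ steps, where $2^{\nu(b)}$ is the largest power of two dividing $b$.
We take for $N$ the largest multiple of $\ell=n^{16}$ that fits, and put the remaining steps into $W_N$.
Since $\sum_{b<N}2^{\nu(b)}\le Nn$, we have
\[
NK=(1-o(1))m,\qquad N=m^{1-o(1)},\qquad t=O(Nn^7).
\]
Divide $\{1,\dots,N\}$ into $J=N/\ell$ \emph{windows} of $\ell$ consecutive indices.

A \emph{configuration} $\theta$ is the list of all gates.
Let $Z$ be the Pauli $Z$ on the first qubit, and define
\[
U_b=W_{b-1}B_{b-1}\cdots W_1B_1,\qquad A_b=U_b^\dagger ZU_b,\qquad T_{ab}=A_aA_b\quad(a<b).
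\]
A \emph{test} $\rho$ is a positive semidefinite operator of trace at most one on the Hilbert space of matrices with inner product $\langle\cdot,\cdot\rangle$. Put
\[
f_b(\rho,\theta)=\sum_{a<b}\langle T_{ab}(\theta),\rho\,T_{ab}(\theta)\rangle.
\]
We call $b$ \emph{visible} if $f_b(\rho,\theta)\ge\beta:=n^{-60}/N$.
We say that $\rho$ \emph{tracks} $\theta$ if at least $(1-\varepsilon)J$ windows contain a visible index.
We will show that a successful estimator yields a test that tracks $\theta$, and that a fixed test tracks very few configurations.

The second part needs two lemmas.
Call $\theta'$ \emph{close} to $\theta$ if they have the same scramblers and corresponding block gates differ by at most $\sigma=n^{-22}$ in operator norm. Put
\[
d_b(\theta,\theta')^2=\sum_{a<b}\dist(B_a,B_a')^2,\qquad r=n^{1/10},\qquad Q=\lfloor e^r\rfloor.
\]

\begin{lemma}\label{lem:bessel}
There is a set of \emph{good} configurations, of probability $1-o(1)$, with the following property.
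Let $\theta$ be good. For each $b$, let $\Theta_b$ be a set of at most $Q$ configurations close to $\theta$.
Suppose that its elements are within $d_b$-distance $3r$ of $\theta$ and have pairwise $d_b$-distance greater than $r$.
Then every test $\rho$ satisfies
\[
\sum_{b}\sum_{\theta'\in\Theta_b}f_b(\rho,\theta')\le2.
\]
\end{lemma}

\begin{lemma}\label{lem:block}
There are a constant $C=C(\varepsilon)$ and a set of \emph{regular} gate lists for one block $B$, of probability at least $1-\varepsilon/2$, such that for all unitaries $V$ and all $0<x\le1$,
\[
\Pr[B\text{ is regular and }\dist(B,V)\le x]\le n^{CK}x^{(9-\varepsilon)K}.
\]
\end{lemma}

Their proofs are in Sections~\ref{sec:bessel} and~\ref{sec:block}.

\medskip\noindent\textbf{Smoothing the estimator.}
Let $Y=\sqrt t\,U+\Gamma$, $\omega=\sqrt{\kappa/\kappa'}$ and $\lambda=\omega/\sqrt{1-\omega^2}$.
With a fresh standard Gaussian $\Gamma'$, set
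\[
F'=F\big(\omega Y+\sqrt{1-\omega^2}\,\Gamma'\big),\qquad\Phi(Y)=\E_{\Gamma'}F',\qquad s=(\Phi(Y),U).
\]
The expectation in the theorem equals $\E[s\mid U]$, and $|s|\le1$.
So it suffices to prove $\Pr[s\ge2\alpha]=o(1)$ for every fixed $\alpha>0$.

The map $\Phi$ is smooth, with derivatives
\begin{equation}\label{eq:derivs}
\Phi^{(1)}[v]=\lambda\,\E_{\Gamma'}\big[(\Gamma',v)F'\big],\qquad
\Phi^{(2)}[v,v']=\lambda^2\,\E_{\Gamma'}\big[\big((\Gamma',v)(\Gamma',v')-(v,v')\big)F'\big].
\end{equation}
By Bessel's inequality for Hermite polynomials, their Hilbert--Schmidt norms are at most $\lambda$ and $\sqrt2\lambda^2$ at every $Y$.

\medskip\noindent\textbf{Response to single gates.}
Let $\partial_b$ be the derivative at $x=0$ under $B_b\mapsto B_be^{\ii xZ}$, with $\Gamma$ held fixed.
This flow translates one Haar random gate, so we may integrate by parts.
The vectors $v_b=\partial_bU=\ii UA_b$ satisfy $\partial_bv_b=-U$ and $\|v_a\|_2=\|\partial_bv_a\|_2=1$.

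Let $\Lambda\le N$ be the operator norm of the Gram matrix $(v_a,v_b)=\tau(A_aA_b)$.
For $a<b$, Eq.~\eqref{eq:second} applied to $W_a$ gives $\E(v_a,v_b)^2=O(D^{-2})$.
Hence $\Pr[\Lambda>2]=O(N^2/D^2)$ and $\E\Lambda^{3/2}=O(1)$.
Define
\[
y_b=(\Phi,v_b),\qquad G_b=\partial_b\Phi=\sqrt t\,\Phi^{(1)}[v_b],\qquad\chi_b=(G_b,v_b).
\]
Then
\begin{equation}\label{eq:frame}
\partial_by_b=\chi_b-s,\qquad\sum_by_b^2\le\Lambda,\qquad\sum_b\|G_b\|_2^2\le\lambda^2t\Lambda.
\end{equation}
For a window $I$, put $\Delta_I=\ell^{-1}\sum_{a\in I}\chi_a-s$, and let $I(b)$ be the window containing $b$.
Integration by parts and Cauchy--Schwarz give
\begin{equation}\label{eq:ibp}
\ell\sum_I\E\Delta_I^2=\sum_b\E\big[\Delta_{I(b)}\,\partial_by_b\big]
\le\E\Big[\Lambda^{1/2}\Big(\sum_b|\partial_b\Delta_{I(b)}|^2\Big)^{1/2}\Big].
\end{equation}
To bound the right side, note that $\partial_bs=(G_b,U)+y_b$ and
\[
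|\partial_b\chi_a|\le t\|\Phi^{(2)}[v_b,v_a]\|_2+\sqrt t\,\|(\Phi^{(1)})^{\mathsf T}v_a\|_2+\|G_a\|_2.
\]
Square the last bound, average over $a\in I(b)$, and sum over $b$.
The first term contributes $O(t^2\Lambda^2/\ell)$, because $\sum_{a,b}\|\Phi^{(2)}[v_b,v_a]\|_2^2\le2\lambda^4\Lambda^2$.
The other two terms and $\partial_bs$ contribute $O(t\Lambda)$.
So \eqref{eq:ibp} is $O(t/\sqrt\ell+\sqrt t)=o(N)$, that is, $\sum_I\E\Delta_I^2=o(J)$.
By Markov's inequality, with probability $1-o(1)$,
\begin{equation}\label{eq:event}
\Lambda\le2\quad\text{and}\quad|\Delta_I|\le\alpha\text{ for all but }o(J)\text{ windows}.
\end{equation}

\medskip\noindent\textbf{From response to tracking.}
Let $F''$ be defined like $F'$, with an independent Gaussian $\Gamma''$.
Since $F'^\dagger F''$ is a contraction,
\[
\rho_Y=\E_{\Gamma',\Gamma''}\,|F'^\dagger F''\rangle\langle F'^\dagger F''|
\]
is a test. It depends on $Y$ alone.
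We claim that it tracks $\theta$ whenever \eqref{eq:event} holds and $s\ge2\alpha$.

In that case all but $o(J)$ windows contain an index $b$ with $\chi_b\ge\alpha$. Select one in each.
Discard those with $\|G_b\|_2^2>n^{24}$; by \eqref{eq:frame} there are $O(J/n)$ of them.
Put $g_b=-\ii G_bA_b$, so that $(g_b,U)=\chi_b\ge\alpha$.
Join two remaining indices by an edge if $(g_a,g_b)\ge\alpha^2/2$.
An independent set of size $k$ satisfies
\[
k^2\alpha^2\le\Big\|\sum g_b\Big\|_2^2\le kn^{24}+k^2\alpha^2/2,
\]
so $k\le2n^{24}/\alpha^2$.
The vertices with fewer than $Jn^{-25}$ smaller neighbors can be colored greedily with $\lceil Jn^{-25}\rceil$ colors.
There are therefore only $O(J/n)$ of them.

For an edge $a<b$, Eq.~\eqref{eq:derivs} and Cauchy--Schwarz give
\[
\frac{\alpha^2}2\le|\langle T_{ab},G_a^\dagger G_b\rangle|
=\lambda^2t\,\big|\E_{\Gamma',\Gamma''}(\Gamma',v_a)(\Gamma'',v_b)\langle T_{ab},F'^\dagger F''\rangle\big|
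\le\lambda^2t\,\langle T_{ab},\rho_YT_{ab}\rangle^{1/2}.
\]
A vertex $b$ with at least $Jn^{-25}$ smaller neighbors thus has $f_b(\rho_Y,\theta)=\Omega(Jn^{-25}t^{-2})=\Omega(n^{-55}/N)$.
It is visible, which proves the claim.

\medskip\noindent\textbf{A fixed test tracks few circuits.}
Call $\theta$ \emph{typical} if it is good and has at most $\varepsilon N$ irregular blocks.
This has probability $1-o(1)$, as the blocks are independent.
We show that every fixed test $\rho$ satisfies
\begin{equation}\label{eq:few}
\Pr[\theta\text{ is typical and tracked by }\rho]\le\exp\big(-(\tfrac92-50\varepsilon)m\log m\big).
\end{equation}
Condition on the scramblers.
Partition $SU(4)$ into $n^{O(1)}$ coarse pieces of diameter at most $\sigma$.
Separately, partition it into $O(m^{30})$ fine pieces of diameter at most $m^{-2}$.
Sort the typical tracked configurations into $n^{O(m)}$ classes according to the coarse pieces of their block gates.
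Members of one class are close, and any one window contributes at most $K\ell\sigma\le1$ to their distance.

Now refine the classes, one window at a time in increasing order.
For a current class $\mathcal K$ and an index $b$ in the next window, consider the members of $\mathcal K$ for which $b$ is visible.
Choose a maximal subset $\Theta_b(\mathcal K)$ of them with pairwise $d_b$-distance greater than $r$.
Label each $\theta\in\mathcal K$ as follows, and split $\mathcal K$ by label.
\begin{itemize}
\item If some $b$ in the window is visible for $\theta$ and $|\Theta_b(\mathcal K)|\le Q$, use a \emph{short} label.
It consists of one such $b$ and a point of $\Theta_b(\mathcal K)$ within $d_b$-distance $r$ of $\theta$.
\item Otherwise use a \emph{long} label, which lists the fine pieces of all block gates in the window.
\end{itemize}

Errors do not accumulate, because a short label constrains the entire past.
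Precisely, after $j$ windows, two members of one class satisfy $d_{j\ell+1}\le2r+2$.
Indeed, their last short label, if there is one, gives $d_b\le2r$.
The rest of that window contributes at most $1$, and the subsequent windows contribute at most $J\cdot K\ell m^{-2}\le1$ in total.
In particular, when $\Theta_b(\mathcal K)$ is chosen, $\mathcal K$ has $d_b$-diameter at most $2r+3\le3r$.

Long labels are rare.
For a given $\theta$, at most $\varepsilon J$ windows have no visible index.
Each other window with a long label contains an index $b$ with $|\Theta_b(\mathcal K)|>Q$, where $\mathcal K$ is the class of $\theta$ at that stage.
Keep $Q$ points from one such set per window, and apply Lemma~\ref{lem:bessel} to $\theta$.
Each point contributes at least $\beta$, so there are at most $2/(Q\beta)=2n^{76}J/Q=o(J)$ such windows.
The number of final classes is therefore at most
\begin{equation}\label{eq:classes}
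n^{O(m)}\,2^J(\ell Q)^J\,O(m^{30})^{(\varepsilon+o(1))m}=\exp\big((30\varepsilon+o(1))m\log m\big).
\end{equation}

Fix a representative of a final class, and let $x=3r/\sqrt{\varepsilon N}=m^{-1/2+o(1)}$.
Every member is within $d_{N+1}$-distance $3r$ of the representative.
So at least $(1-2\varepsilon)N$ of its blocks are both regular and within distance $x$ of the corresponding blocks of the representative.
By Lemma~\ref{lem:block} and independence, the class lies in a set of probability at most
\[
2^N\big(n^{CK}x^{(9-\varepsilon)K}\big)^{(1-2\varepsilon)N}\le\exp\big(-(\tfrac92-10\varepsilon)m\log m\big).
\]
Multiplying by \eqref{eq:classes} proves \eqref{eq:few}.

\medskip\noindent\textbf{Change of measure.}
Compare the law of $(\theta,Y)$ with the law in which $Y$ is a standard Gaussian independent of $\theta$.
The likelihood ratio is
\[
\exp\big(\sqrt t\,(Y,U)-t/2\big)=\exp\big(t/2+\sqrt t\,(\Gamma,U)\big).
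\]
Under the true law it is at most $\exp(t/2+t^{3/4})$ with probability $1-o(1)$.
Under the independent law, \eqref{eq:few} applies to $\rho_Y$. Therefore
\begin{align*}
\Pr[s\ge2\alpha]&\le o(1)+\Pr[\theta\text{ is typical and tracked by }\rho_Y]\\
&\le o(1)+\exp\big(t/2+t^{3/4}-(\tfrac92-50\varepsilon)m\log m\big)=o(1),
\end{align*}
since $\kappa'<9-100\varepsilon$.
\end{proof}

\section{Growth of complexity}\label{sec:growth}
Ordinary rounding of the gates needs precision $1/m$ and would lose a factor of two in the slope.
We avoid this by taking convex combinations, as in randomized gate synthesis~\cite{Cam17,KMB23}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R\le m$.
Up to a phase, a two-qubit gate is a product of rotations about $XX$, $YY$ and $ZZ$, with single-qubit gates before and after~\cite{KC01}.
Merging neighboring single-qubit gates in an $R$-gate circuit leaves $2R+n$ of them, each a product of three rotations.
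Including a global phase, the circuit is thus a product of $M=9R+3n+1$ factors $e^{\ii xP}$.
The Pauli strings $P$ depend only on the sequence of qubit pairs.

Let $k=\lceil\sqrt m\log m\rceil$, and let $\mathcal C_R$ consist of these products with all angles in $(2\pi/k)\mathbb Z$. Then
\begin{equation}\label{eq:net}
\log|\mathcal C_R|\le2R\log n+M\log k=\tfrac92R\log m+o(m\log m).
\end{equation}
The point $\cos(\pi/k)(\cos x,\sin x)$ lies in the regular $k$-gon with vertices at these angles.
As $e^{\ii xP}=\cos x+\ii\sin x\,P$, it follows that $\cos(\pi/k)^MV$ is in the convex hull of $\mathcal C_R$ for every $R$-gate circuit $V$ with any global phase.
Moreover, $\cos(\pi/k)^M=1-O(M/k^2)=1-o(1)$. Hence
\begin{equation}\label{eq:round}
\sup_V|\langle V,U\rangle|\le\max_{V\in\mathcal C_R}(V,U)+o(1).
\end{equation}

Let $F(Y)$ maximize $(V,Y)$ over $V\in\mathcal C_R$, and let $V_*$ maximize $(V,U)$.
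At $Y=\sqrt{t_0}\,U+\Gamma$ we have $(F,Y)\ge(V_*,Y)$.
Average over $\Gamma$ and use $\E\max_{V\in\mathcal C_R}(V,\Gamma)\le\sqrt{2\log|\mathcal C_R|}$. This gives
\begin{equation}\label{eq:mle}
(V_*,U)\le\E_\Gamma(F,U)+\sqrt{\frac{2\log|\mathcal C_R|}{t_0}}\le\E_\Gamma(F,U)+\sqrt{\frac{9R}{\kappa m}}+o(1).
\end{equation}
Apply Theorem~\ref{thm:est} with $\kappa$ sufficiently close to $9$ and $\alpha$ sufficiently small.
Together with \eqref{eq:round}, this proves \eqref{eq:fidelity} with $\varepsilon/2$ in place of $\varepsilon$, for any one sequence $R=R(n)\le m$.
Take a union bound over the $O(1/\varepsilon)$ multiples of $\lfloor\varepsilon m/2\rfloor$ up to $m$, and pad other circuits with identity gates.
As \eqref{eq:fidelity} is trivial for $R\ge m$, it holds for all $R$.

Finally, $\|U-V\|_\infty\le\delta$ implies $(V,U)\ge1-\delta^2/2$, which gives \eqref{eq:complexity}.
\end{proof}

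\begin{remark}
For $R=m$, Eqs.~\eqref{eq:round} and~\eqref{eq:mle} give $\E_\Gamma(F,U)\ge1-\sqrt{9/\kappa}-o(1)$ for every $\kappa>0$.
So the constant $9$ in Theorem~\ref{thm:est} is optimal.
\end{remark}

\begin{remark}\label{rem:ancilla}
Suppose the competing circuit has $n'$ ancillas, and let $V$ be its matrix block between the all-zero input and output states of the ancillas.
Then $V$ is a contraction, and the proof applies with $n+n'$ in place of $n$ in $M$ and in the first bound of \eqref{eq:net}.
Nothing changes if $n'=m^{o(1)}$.
In general at most $2R$ ancillas are touched, so \eqref{eq:fidelity} holds for any number of ancillas with $19R/(9m)$ in place of $R/m$.
\end{remark}

\section{Proof of Lemma~\ref{lem:bessel}}\label{sec:bessel}
The scramblers make different blocks approximately free in the sense of Voiculescu~\cite{Voi91}.
We need this for all nearby configurations at once, and there are too many for a direct union bound.
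We first treat perturbations of a sparse set of blocks.
We then reach general perturbations by random subsampling, in the spirit of Maurey's method~\cite{Pis81}, followed by polynomial extrapolation.

\begin{proof}[Proof of Lemma~\ref{lem:bessel}]
\textbf{The free model.}
Take the free product of $N$ copies of the matrix algebra with trace $\tau$, one for each \emph{site} $j$.
Let $\varphi$ be the free product trace, and $\|H\|_\varphi^2=\varphi(H^\dagger H)$.
Let $\pi$ be the $*$-homomorphism sending a matrix $x$ at site $j$ to $U_j^\dagger xU_j$.
If $X_1,X_2$ and $Y_1,Y_2$ involve disjoint sets of sites, then~\cite[Lecture 5]{NS06}
\begin{equation}\label{eq:free}
\begin{split}
\varphi(X_1Y_1X_2Y_2)={}&\varphi(X_1X_2)\varphi(Y_1)\varphi(Y_2)+\varphi(X_1)\varphi(X_2)\varphi(Y_1Y_2)\\
&-\varphi(X_1)\varphi(X_2)\varphi(Y_1)\varphi(Y_2).
\end{split}
\end{equation}
In particular, $\varphi(X_1Y_1X_2)=\varphi(X_1X_2)\varphi(Y_1)$.
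Also $\varphi(X_1ZX_2Z)=\varphi(X_1)\varphi(X_2)$ if $Z$ is at a site not used by $X_1,X_2$.

A \emph{letter} at site $j$ is a phase times $Z^{e}(B_j^\dagger B_j')^{\pm1}Z^{e'}$.
Here $e,e'\in\{0,1\}$, and the gates of $B_j'$ are within $\sigma$ of those of $B_j$.
The letter is \emph{active} if $B_j'\ne B_j$.
A \emph{hairpin} is a product $x_1\cdots x_Nx_N'\cdots x_1'$, where $x_j,x_j'$ are letters at site $j$.
Adjoints of hairpins are hairpins.
A \emph{word} is a product of two hairpins.
It is \emph{sparse} if each dyadic interval $I=(i2^\nu,(i+1)2^\nu]$ contains the sites of at most $n^2+|I|n^{-10}$ of its active letters.

\medskip\noindent\textbf{Sparse words.}
We construct an event of probability $1-o(1)$, which defines the good configurations, on which
\begin{equation}\label{eq:sparse}
|\tau(\pi(H))-\varphi(H)|\le2^{-n/5}\qquad\text{for every sparse word }H.
\end{equation}

Fix unitaries $X_1,X_2,Y_1,Y_2$.
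Let $\mathcal E(W)$ be $\tau(X_1W^\dagger Y_1WX_2W^\dagger Y_2W)$ minus the right side of \eqref{eq:free} evaluated with $\tau$.
This defect is multilinear in the four matrices, and bounded by four times the product of their operator norms.
By the formula for second Haar moments, its Haar mean is $O(D^{-2})$.
It is $4D^{-1/2}$-Lipschitz, so \eqref{eq:conc} gives $\E_{\mathrm{Haar}}|\mathcal E|^{2q}\le(O(q)/D^2)^q$.

Writing the trace with a swap operator shows that $\mathcal E(W)=\Tr(MW^{\otimes2,2})$ for a matrix $M$ of trace norm at most $D+3\le2D$.
Let $W$ have $w$ steps, where $n^3\le w\le m$, and put $q=\lfloor\gamma w/(4n)\rfloor$.
Then \eqref{eq:gap} and Markov's inequality give
\begin{equation}\label{eq:tail}
\Pr[|\mathcal E(W)|>D^{-1/4}]\le D^{q/2}\Big((O(q)/D^2)^q+(2D)^{2q}e^{-\gamma w}\Big)=e^{-\Omega(w)}.
\end{equation}

Now fix $b<N$ and write $\nu=\nu(b)$.
Condition on all gates outside $W=W_b$, which has $w=2^\nu n^3$ steps.
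Consider a sparse word supported on the dyadic interval with halves $I_0=(b-2^\nu,b]$ and $I_1=(b,b+2^\nu]$.
Up to a cyclic shift, it has four factors supported alternately on $I_0$ and $I_1$.
After applying $\pi$ and conjugating by $B_bU_b$, it takes the form $X_1W^\dagger Y_1WX_2W^\dagger Y_2W$, with four unitaries that do not depend on $W$.
We reduce all such quadruples to a list of $e^{o(w)}$ unitary quadruples, also independent of $W$.
Phases can be ignored.
There are $e^{O(2^\nu)}$ choices for the exponents in the letters and for the positions of the active letters.
\begin{itemize}
\item Suppose $2^\nu\ge n^7$.
Round every perturbed gate in the active letters to a fixed net of mesh $1/(mD)$.
This changes $\mathcal E$ by $O(1/D)$ and leaves $e^{O(n^7)}$ choices per active letter.
The logarithm of the list size is $O\big(2^\nu+n^7(n^2+2^\nu n^{-10})\big)=o(w)$.
\item Suppose $2^\nu<n^7$.
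Each of the four matrices contains at most $2n^{13}$ perturbed gates.
Expand each as $g'=g(1+\sum_Pc_PP)$ over the $16$ two-qubit Paulis, where $|c_P|\le\sigma$.
The matrix becomes a linear combination of unitaries with Pauli insertions.
The coefficients of the terms with $i$ insertions have total modulus at most $(32n^{13}\sigma)^i\le2^{-i}$.
Keeping $i\le n$ changes $\mathcal E$ by $O(1/D)$ and leaves coefficients of total modulus at most $2$.
The logarithm of the list size is $O(2^\nu+n\log n)=o(w)$.
\end{itemize}
By \eqref{eq:tail} and a union bound, with probability $1-Ne^{-\Omega(n^3)}$ all these defects are $O(D^{-1/4})$, for every $b$.

Let $\eta_\nu$ be the largest error in \eqref{eq:sparse} for sparse words supported on a dyadic interval of length $2^\nu$. Then $\eta_0=0$.
The right side of \eqref{eq:free} has ten factors, each of modulus at most one.
Each is the trace of a sparse word supported on one half of the interval.
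Thus $\eta_{\nu+1}\le10\eta_\nu+O(D^{-1/4})$.
The final error is $O(N^4D^{-1/4})$, which proves \eqref{eq:sparse}.

\medskip\noindent\textbf{Extrapolation.}
Let $\theta$ be good, and let $\theta'$ be close to $\theta$ with $d_b(\theta,\theta')\le3r$.
For $j<b$, let $u_j$ be the letter $B_j^\dagger B_j'$, with its phase chosen so that $\tau(u_j)\ge0$.
Then $\|u_j-1\|_2^2\le2\dist(B_j,B_j')^2$.
Up to a phase, $U_j(\theta')=U_j\pi(u_{j-1}\cdots u_1)$.
Hence $T_{ab}(\theta')=\pi(H)$ for the hairpin
\begin{equation}\label{eq:hairpin}
H=u_1^\dagger\cdots u_{a-1}^\dagger\,(Zu_a^\dagger)\,u_{a+1}^\dagger\cdots u_{b-1}^\dagger\;Z\;u_{b-1}\cdots u_1,
\end{equation}
whose two $Z$'s are at sites $a$ and $b$.

Define the polynomial $H(z)$ by replacing each factor $u_j^{\pm1}=1+E$ with $1+zE$.
A \emph{tail} of $H(z)$ is a product of some number of its rightmost factors, possibly all of them.
For $0\le p\le n^{-12}$, a tail $S(p)$ is the mean of a random hairpin: keep each factor $u_j^{\pm1}$ independently with probability $p$, and otherwise replace it by $1$.
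In a word formed from two independent such hairpins, the expected number of active letters in $I$ is at most $4|I|n^{-12}$.
By the Chernoff bound, the word is sparse except with probability $O(N2^{-n^2})$.
So for any two tails, possibly with different $a,b,\theta'$,
\begin{equation}\label{eq:smallp}
\big|\langle\pi S(p),\pi S'(p')\rangle-\varphi\big(S(p)^\dagger S'(p')\big)\big|\le2^{1-n/5}\qquad(0\le p,p'\le n^{-12}).
\end{equation}

In the free model, \eqref{eq:free} shows that the norm of a tail is the product of the norms of its factors.
We have $\tau(E)=-\|E\|_2^2/2$ and $\sum\|E\|_2^2\le36r^2$. Thus, for complex $z$,
\[
\|S(z)\|_\varphi^2=\prod\|1+zE\|_2^2\le\exp\big(36r^2(|z|+|z|^2)\big).
\]
Take nodes $p_i=ih$ for $0\le i\le k$, where $h=n^{-13}$ and $k=\lfloor n/(500\log_2n)\rfloor$.
Square brackets denote divided differences.
Cauchy's formula on the circle $|z|=2n^{1/4}$ gives
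\begin{equation}\label{eq:divided}
\|S[p_0,\dots,p_k]\|_\varphi\le2n^{-k/4}e^{O(n^{7/10})}=2^{-n/2000+o(n)}.
\end{equation}
This divided difference is a linear combination of the $S(p_i)$.
Its coefficients have total modulus $(2/h)^k/k!\le2h^{-k}$, and $h^{-k}\le2^{13n/500}$.
By \eqref{eq:smallp}, its squared norm changes by $O(2^{26n/500-n/5})$ under $\pi$.
So the bound $2^{-n/2000+o(n)}$ also holds for $\|\pi S[p_0,\dots,p_k]\|_2$.

If $S^+(z)=(1+zE)S(z)$, the Leibniz rule reads
\[
S^+[p_0,\dots,p_k,1]=(1+E)\,S[p_0,\dots,p_k,1]+E\,S[p_0,\dots,p_k].
\]
The factors $1+E$ and $Z$ are unitary, and $\|E\|_\infty\le2$.
Adding the factors of $H$ one at a time therefore bounds $H[p_0,\dots,p_k,1]$ by $4N\,2^{-n/2000+o(n)}$, both in $\|\cdot\|_\varphi$ and in $\|\pi(\cdot)\|_2$.
By Newton's interpolation formula, $H=H(1)$ is within this distance of
\[
\sum_{j=0}^kH[p_0,\dots,p_j]\prod_{i<j}(1-p_i).
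\]
This is a linear combination of the $H(p_i)$ with coefficients of total modulus at most $4h^{-k}$.
Applying \eqref{eq:smallp} once more, any two hairpins of the form \eqref{eq:hairpin} satisfy
\begin{equation}\label{eq:dense}
|\langle\pi H,\pi H'\rangle-\varphi(H^\dagger H')|\le N\,2^{-n/2000+o(n)}.
\end{equation}

\medskip\noindent\textbf{The Gram matrix.}
Consider the at most $N^2Q$ vectors $T_{ab}(\theta')$ with $a<b$ and $\theta'\in\Theta_b$.
We first bound their Gram matrix in the free model.
Entries with different $b$ vanish, because the larger of the two sites carries a single traceless letter.
For equal $b$, write \eqref{eq:hairpin} as $x_1\cdots x_{b-1}Zu_{b-1}\cdots u_1$. Then \eqref{eq:free} gives
\[
\varphi(H^\dagger H')=\Big\langle\bigotimes_{j<b}x_j,\bigotimes_{j<b}x_j'\Big\rangle\prod_{j<b}\langle u_j,u_j'\rangle.
\]
For a fixed configuration, the tensors $\bigotimes_jx_j$ are orthonormal as $a$ varies, since $\tau(Z)=0$.
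So the diagonal blocks, one per element of $\Theta_b$, are identity matrices.
The block for distinct $\theta',\theta''\in\Theta_b$ has operator norm at most
\[
\prod_{j<b}\big(1-\dist(B_j',B_j'')^2\big)^{1/2}\le e^{-r^2/2}.
\]
By \eqref{eq:dense}, the true Gram matrix has norm at most
\[
1+Qe^{-r^2/2}+N^3Q\,2^{-n/2000+o(n)}\le2,
\]
where we used $3c<1/2000$.
The operator $\sum|T_{ab}(\theta')\rangle\langle T_{ab}(\theta')|$ has the same norm.
Taking its trace against $\rho$ proves the lemma.
\end{proof}

\section{Proof of Lemma~\ref{lem:block}}\label{sec:block}
Ref.~\cite{HFK22} bounds exact complexity through the rank of the map from gates to unitaries.
We need almost nine directions per gate, together with a lower bound on the singular values.

\begin{proof}[Proof of Lemma~\ref{lem:block}]
Perturb each gate as $g\mapsto\exp(\ii\sum_P\xi_{g,P}P)g$, where $P$ runs over the $15$ nontrivial Paulis on its qubits.
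The differential $\mathcal D\xi=-\ii B^\dagger\partial_\xi B$ maps $\mathbb R^{15K}$ to traceless Hermitian matrices.
Call the block regular if
\begin{equation}\label{eq:regular}
\|\mathcal D\xi\|_2\ge n^{-C_1}|\xi|\quad\text{on some subspace of dimension at least }(9-\varepsilon)K.
\end{equation}
We first show that this has probability at least $1-\varepsilon/2$ for a suitable $C_1=C_1(\varepsilon)$.

Put $\eta=\varepsilon/27$.
Cut the block into \emph{slabs} of $\lceil w_0/\eta\rceil$ steps, separated by gaps of $w_0=\lceil20\gamma^{-1}\log n\rceil$ steps, and ignore an incomplete last slab.
A slab has $L=O_\varepsilon(\log n)$ layers.
We use only slab gates at distance more than $L+1$ from both ends of the chain.
There are at least $(1-2\eta)K$ of these.
For each, we use the nine Paulis that are nontrivial on both qubits.

\medskip\noindent\textbf{One slab.}
Up to a common conjugation, the corresponding columns of $\mathcal D$ are these Paulis evolved to the end of the slab.
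After $j$ layers, an operator starting on $(i,i+1)$ is supported on $[i-j,i+1+j]$.
Its \emph{extremal part} is its projection onto Pauli strings that are nontrivial at both endpoints.

The next extremal part depends only on the present one.
It is obtained by applying an isometry in the interior and a linear map at each endpoint.
At the left endpoint this map is $M_g:\mathbb R^3\to\mathbb R^{12}$, which sends $P$ to the part of $g(1\otimes P)g^\dagger$ that is nontrivial on the first qubit.
The right endpoint is the mirror image.
The smallest singular value of $M_g$ is at least $\det(M_g^{\mathsf T}M_g)^{1/2}$, because all singular values are at most one.
This determinant is real analytic on $SU(4)$, and equals $1$ when $g$ is a multiple of the swap.
Its logarithm is therefore integrable.
Consequently, the map from the nine coefficients of a gate $g$ to the final extremal part has smallest singular value $s_g$ with $\E\log(1/s_g)=O(L)$.

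Order the gates from the last layer to the first.
The evolved operators of the gates preceding $g$ in this order are supported on shorter intervals, or on different intervals of the same length.
They are thus orthogonal to all strings that are extremal for $g$.
By Gram--Schmidt, the Gram matrix $\mathcal G$ of the slab's columns satisfies $\det\mathcal G\ge\prod_gs_g^{18}$.

Let $\mu_1,\dots,\mu_k$ be the eigenvalues of $\mathcal G$. They sum to $k$, so
\[
\E\sum_i\max\{0,\log(1/\mu_i)\}\le\E\log(1/\det\mathcal G)+k\le C_0Lk
\]
for an absolute constant $C_0$.
The expected fraction of eigenvalues below $e^{-C_0L/\eta^2}=n^{-O_\varepsilon(1)}$ is therefore at most $\eta^2$.
With probability at least $1-\eta$, all slabs together have at most $9\eta K$ such eigenvalues.

\medskip\noindent\textbf{Different slabs.}
For each slab choose an orthonormal basis of the span of its evolved Paulis, as a measurable function of its own gates.
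Conjugate these bases to the start of the block.
An inner product between different slabs has the form in \eqref{eq:second}, where $W$ is the gap after the earlier slab.
Its second moment is $O(n^{-20})$, and there are $O(n^{12})$ pairs.
With probability $1-o(1)$, the joint Gram matrix of the bases is therefore at least half the identity.
On this event, $\|\mathcal D\xi\|_2^2$ is at least half the sum of the squared norms contributed by the slabs.
The remaining eigenvectors span a space of dimension at least $(9-27\eta)K$, and \eqref{eq:regular} follows.

\medskip\noindent\textbf{Volume.}
The regular set is covered by $n^{O_\varepsilon(K)}$ coordinate balls $|\xi|\le n^{-C_1-7}$ centered at regular points.
To see this, partition each copy of $SU(4)$ into pieces of sufficiently small inverse-polynomial diameter, and choose a regular point in each product of pieces that contains one.
On each ball the Haar density is $e^{O(K)}$.

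The map $\Psi(\xi)=B\otimes\overline B$ has second derivative of norm $O(K)$.
At the center, $\|\partial_\xi\Psi\|_2=\sqrt2\|\mathcal D\xi\|_2$.
Hence, within the ball,
\[
\|\Psi(\xi)-\Psi(\xi')\|_2\ge n^{-C_1}|\xi-\xi'|
\]
whenever $\xi-\xi'$ lies in the subspace \eqref{eq:regular} of the center.
By \eqref{eq:dist}, the set $\{\dist(B,V)\le x\}$ meets each translate of this subspace in a set of diameter at most $3n^{C_1}x$.
By Fubini's theorem, its measure within the ball is at most $n^{O_\varepsilon(K)}x^{(9-\varepsilon)K}$.
Summing over the balls proves the lemma.
\end{proof}

\section{Outlook}
Several questions remain open.
\begin{itemize}
\item At a fixed error $\delta$, our upper and lower bounds on the slope differ by at most $\delta^2$.
We expect the upper bound to be the truth:
\begin{conjecture}
Assume \eqref{eq:range} and fix $\varepsilon>0$. With probability $1-o(1)$, every circuit with at most $(1-\varepsilon)m$ gates has process fidelity $o(1)$ with $U$.
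\end{conjecture}
Theorem~\ref{thm:est} is already sharp, so a proof would have to replace the step \eqref{eq:mle}.

\item The small constant $c$ comes from the extrapolation in Lemma~\ref{lem:bessel}, and we have not optimized it.
It would be interesting to reach $m=4^{(1-o(1))n}$, as in Ref.~\cite{Li26}, and to obtain an exponentially small failure probability.

\item The test $\rho_Y$ is built by multiplying two estimates of $U$.
We do not know a substitute that gives the slope of the state complexity of $U|0^n\rangle$.

\item We have treated Haar random brickwork circuits only.
If nearest-neighbor pairs are drawn at random, as in Ref.~\cite{Haf23}, a constant fraction of the gates can be merged exactly, so the slope is below one.
Its value is open, both for Haar random gates and for the gate set of that work.
\end{itemize}

\end{document}
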